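\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbC}{\mathbb C}\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
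\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\oQ}{\overline Q}\newcommand{\oK}{\overline K}\newcommand{\oY}{\overline Y}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Moduli of log Calabi-Yau pairs fibered over a torus]{Moduli of log Calabi-Yau pairs fibered in surfaces over a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hacking, Keel and Yu conjectured that the stable pair compactification of any moduli space of polarized log Calabi-Yau pairs with maximal boundary is finitely covered by a complete toric variety.
Alexeev, Arg\"uz and Bousseau proved this for surfaces.
We prove it in every dimension $n$ for pairs whose interior has first Betti number at least $n-2$.
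Such pairs need not be rational, and so need not contain a torus.
We describe their homogeneous coordinate rings by a basis and a finite list of Laurent polynomials, whose coefficients are the coordinates on the toric cover.
The main tool is a Weyl invariant basis of sections on the universal Looijenga pair, which remains valuatively independent under every specialization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of main results}

We first describe the result informally, and then give the exact statements.

Keel and Yu \cite{KY} attach to an affine log Calabi-Yau variety containing a torus a mirror algebra with a canonical basis.
Its spectrum is a family of log Calabi-Yau varieties over a toric base.
Hacking, Keel and Yu \cite{HKY} glue such families over a complete toric variety, and expect every moduli space of polarized log Calabi-Yau pairs with maximal boundary to arise in this way (see also \cite[\S 1.1]{KWY}).
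This would make all these moduli spaces toric, up to a finite cover.

We prove this prediction for the pairs whose interior maps to a torus with fibers of dimension at most two.
The family we construct has the predicted shape: it is the $\Proj$ of an algebra with a distinguished basis, whose structure constants are regular functions on a toric variety.
We obtain it from the pair itself, without passing to a mirror.

\begin{definition}
A \emph{maximal pair} $(X,E)$ is a connected smooth projective complex variety $X$ with an snc divisor $E\in|-K_X|$ that has a 0-stratum.
Its \emph{interior} is $U=X\setminus E$.
A \emph{triple} $(X,E,\Theta)$ is a maximal pair with an effective ample divisor $\Theta$ containing no 0-stratum of $E$.
\end{definition}

For $0<\epsilon\ll1$ the pair $(X,E+\epsilon\Theta)$ is stable.
Let $Q$ be a connected component of the coarse moduli space of triples, and $\oQ$ its closure in the moduli space of stable pairs.

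\begin{conjecture}[{\cite[Conjectures 1.1, 1.2]{HKY}}]\label{conj}
The variety $Q$ is unirational.
Moreover, there is a finite surjective morphism from a complete toric variety to $\oQ$.
\end{conjecture}

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds whenever the triples in $Q$ have dimension $n\ge2$ and $b_1(U)\ge n-2$.
\end{theorem}

\begin{remark}
For toric pairs the conjecture follows from Alexeev's work \cite{Al}.
It is proved in \cite{HKY} for del Pezzo surfaces with a cycle of $(-1)$-curves and $\Theta\in|-K_X|$, and by Alexeev, Arg\"uz and Bousseau \cite{AAB} for all surfaces, using mirror symmetry.
For $n=2$ our hypothesis is empty, and we obtain a new proof for surfaces; we do not use \cite{AAB}.

The number $b_1(U)$ is the rank of $\cO(U)^*/\bbC^*$, that is, the number of independent linear relations among the components of $E$ in $\Pic X$.
So the theorem covers every threefold whose boundary components are linearly dependent.
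It also covers, in every dimension, the pairs for which $E$ has at least $n+\rho(X)-2$ components.
These are the pairs of complexity at most two, whose birational geometry is studied in \cite{MY}.
We assume no positivity of $-K_X$ and no bound on $\rho(X)$, and $U$ need not be affine.

We do not prove the whole conjecture.
Our argument says nothing when $b_1(U)<n-2$, for instance about threefolds whose interior has no nonconstant unit.
See Remark \ref{rem:hypothesis} for where the hypothesis enters.
\end{remark}

\begin{example}
Let $V$ be a smooth cubic threefold, and $E_1,E_2$ two smooth hyperplane sections meeting in a triangle of lines.
At a vertex of the triangle they have local equations $w=0$ and $w=xy$.
Blowing up two of the lines in turn gives a maximal pair with interior $V\setminus(E_1\cup E_2)$, and $b_1=1$.
Theorem \ref{thm:main} applies to it, with any polarization.
It is irrational by \cite{CG}, so it contains no open torus.
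\end{example}

\subsection{Bases on Looijenga pairs}

Marked Looijenga pairs of a given type form a family $Y_a$ over a torus $T$, obtained by blowing up boundary points of a toric surface \cite{GHK}.
Sections of a line bundle $L$ are then Laurent polynomials in the parameters $a$ and the toric coordinates $x=(x_1,x_2)$.
The symmetries of the polarized Picard lattice form a finite group $G$ acting on $T$.

\begin{theorem}[see Theorem \ref{thm:basis}, Proposition \ref{prop:invariant} and Lemma \ref{lem:quotient}]\label{thm:intro_basis}
Assume $L$ is ample on some $Y_a$.
Then $T/G$ is an affine toric variety, and the section ring of $L$ has a $G$-invariant $\bbC[T]$-basis $(\theta_p)$ with the following property.
For every valued field $(K,\mu)$, every $a\in T(K)$, every Gauss valuation $v$ on $K(x)$, and all $c_p\in K$, we have in each degree
\[v\Big(\sum c_p\theta_p(a)\Big)=\min_p\big(\mu(c_p)+v(\theta_p(a))\big).\]
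Moreover $v(\theta_p(a))$ depends only on $p$, $\mu(a)$ and $v(x)$.
\end{theorem}

The displayed property is called valuative independence.
It was proved for theta functions of Looijenga pairs by Mandel \cite{Ma}, and for cluster theta functions in \cite{CMMM}.
Blum and Liu \cite{BL} construct independent bases on general Calabi-Yau pairs and their one-parameter degenerations, and we borrow from them the reduction to the freeness of a Rees module.
For moduli we need more: one basis must work for all degenerations at once, and it must descend to $T/G$.

\subsection{Homogeneous coordinate rings}

The units of $U$ fiber it in Looijenga pairs over a torus with coordinates $z=(z_1,\dots,z_{n-2})$.
The fibration is classified by a rational map $\chi\colon\Gm^{n-2}\dashrightarrow T/G$.
This is a multiplicative version of the description of del Pezzo fibrations in \cite{FMW}.
Since $T/G$ is toric, $\chi$ is a monomial in finitely many Laurent polynomials $g_j(z)$.

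\begin{theorem}[see Section \ref{sec:ring}]\label{thm:intro_ring}
Let $(X,E,\Theta)$ be a triple as in Theorem \ref{thm:main}.
Then $\bigoplus_mH^0(X,m\Theta)$ has a basis consisting of products
\[z^\alpha\prod_jg_j^{k_j(p)}\cdot\theta_p.\]
We obtain a flat family of graded rings with the same basis by translating $\chi$ and varying each $g_j$ freely within its Newton polytope.
If the triple is very general in $Q$, this family, with a varying equation for $\Theta$, dominates $Q$.
\end{theorem}

By Theorem \ref{thm:intro_basis}, the stable limit of any degeneration in this family is found by rescaling the basis by monomials.
This gives Theorem \ref{thm:main}.

\subsection{Outline of the paper}

In Section \ref{sec:pairs} we study the fibration defined by the units.
In Section \ref{sec:basis} we construct the basis on the universal Looijenga pair, using Frobenius splitting and the minimal model program.
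In Section \ref{sec:weyl} we descend it to $T/G$.
In Section \ref{sec:ring} we prove Theorem \ref{thm:intro_ring}, and in Section \ref{sec:limits} we compute the stable limits.

\medskip
\noindent\textbf{Conventions.}
Valuations are real valued and trivial on the ground field.
For a valued field $(K,\mu)$ and $y\in\bbR^r$, the \emph{Gauss valuation} on $K(x_1,\dots,x_r)$ is $v_{\mu,y}(\sum c_ex^e)=\min(\mu(c_e)+\langle e,y\rangle)$.
For a Laurent polynomial $f$ and a weight $w$, we write $f^\trop(w)$ for the least weight of a monomial of $f$, and $\init_wf$ for the sum of the terms of that weight.
Elements $f_1,\dots,f_b$ are \emph{orthogonal} for $v$ over $K$ if $v(\sum c_if_i)=\min v(c_if_i)$ for all $c_i\in K$.
A Gauss valuation extends to $\bigwedge^b_KK[x^{\pm1}]$, and we have Hadamard's inequality
\begin{equation}\label{eq:hadamard}
v(f_1\wedge\dots\wedge f_b)\ge\textstyle\sum v(f_i).
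\end{equation}
For nonzero $f_i$, equality holds exactly when they are orthogonal.

\section{Maximal pairs and their units}\label{sec:pairs}

The goal of this section is Proposition \ref{prop:fiber}, which describes the generic fiber of the map given by the units.
We use the following standard facts on a maximal pair $(X,E)$, see \cite[Theorem 4.40]{Ko} and \cite{KX1}.
Every closed stratum, with its induced boundary, is a maximal pair.
Any two 0-strata are joined by a chain of 1-strata, each a $\bbP^1$ containing exactly two 0-strata.
The variety $X$ is rationally connected, so $\Pic X$ is a lattice.

Let $\eta$ be a nonzero top degree form of a function field over $\bbC$.
For a divisorial valuation $v=c\cdot\ord_\Gamma$ put $A_\eta(v)=c(1+\ord_\Gamma\eta)$, and put $A_\eta=0$ on the trivial valuation.
This number is unchanged when $v$ is extended to a finite field extension.
We abbreviate $\dlog x=\bigwedge_idx_i/x_i$.

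\begin{lemma}\label{lem:gauss}
Let $\eta$ be a top form of a function field $F$, and $v$ a divisorial valuation of $F(x_1,\dots,x_r)$ with restriction $\mu$ to $F$.
Then $A_{\dlog x\wedge\eta}(v)\ge A_\eta(\mu)$, with equality if and only if $v$ is a Gauss valuation over $\mu$.
\end{lemma}
\begin{proof}
Choose a smooth model $V$ of $F$ and a smooth divisor $H$ such that $\mu$ is proportional to $\ord_H$ and $\eta$ has no zeros or poles off $H$.
If $\mu$ is trivial, take $H=\emptyset$.
The difference of the two sides is the log discrepancy of $v$ for the snc pair $(V,H)\times(\bbP^1,0+\infty)^r$.
The lc places of an snc pair are its monomial valuations.
\end{proof}

\begin{lemma}\label{lem:units}
Let $q$ be a 0-stratum of an $n$-dimensional maximal pair.
The orders along the components through $q$ embed $\cO(U)^*/\bbC^*$ as a saturated sublattice of $\bbZ^n$.
\end{lemma}
\begin{proof}
Suppose the orders of a unit $u$ at $q$ are divisible by $l\ge0$.
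If $C$ is a 1-stratum joining $q$ to $q'$, then $\Div(u)\cdot C=0$ shows that the same holds at $q'$.
Hence $\Div(u)$ is divisible by $l$.
For $l=0$ this makes $u$ constant.
For $l>0$ it makes $u$ an $l$-th power, because $\Pic X$ is torsion free.
\end{proof}

\begin{proposition}\label{prop:fiber}
Let $z_1,\dots,z_{n-2}$ be a basis of a saturated sublattice of $\cO(U)^*/\bbC^*$.
After blowing up strata, $z$ extends to a surjective morphism to $(\bbP^1)^{n-2}$.
Its generic fiber is a Looijenga pair $(Y,D)$ over $K=\bbC(z)$.
All nodes of $D$ are $K$-rational, and all components of $D$ are geometrically irreducible.
\end{proposition}
\begin{proof}
The divisors of the $z_i$ are supported on $E$, so blowups of strata make $z$ a morphism.

We claim that if $k$ multiplicatively independent units define a morphism from a maximal pair to $(\bbP^1)^k$, then some $k$-dimensional stratum dominates the target.
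First let $k=1$.
If $\dim X\ge2$ then $E$ is connected, so some component of $E$ lies in neither $z_1^{-1}(0)$ nor $z_1^{-1}(\infty)$.
By Lemma \ref{lem:units}, $z_1$ is nonconstant on it.
Repeating this, we reach a 1-stratum $C$ on which $z_1$ is nonconstant.
Now let $k>1$.
A connected component of a general fiber of $z_1$ that meets $C$ is a maximal pair.
The units $z_2,\dots,z_k$ stay independent on it, by Lemma \ref{lem:units} at a 0-stratum of $C$.
The claim follows by induction on $k$.

Let $Z$ be any $(n-2)$-dimensional stratum dominating $(\bbP^1)^{n-2}$.
The form $\dlog z$ has log poles on $Z$, so it is a multiple of the volume form of $Z$.
Thus the interior of $Z$ is \'etale over $\Gm^{n-2}$, and no boundary component of $Z$ dominates a divisor of $\Gm^{n-2}$.
By purity, the normalization of $\Gm^{n-2}$ in $\bbC(Z)$ is an isogeny.
The $z_i$ have order zero along the two components containing $Z$.
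So by Lemma \ref{lem:units}, their orders at a 0-stratum of $Z$ form a unimodular matrix.
Hence the isogeny is trivial and $\bbC(Z)=K$.

We have shown that $D$ has nodes and that they are $K$-rational.
The smooth $K$-variety $Y$ has a rational point, so it is geometrically irreducible, and $(Y,D)$ is a Looijenga pair.
Each component of $D$ contains a node, so the same argument applies to it.
\end{proof}

\section{Orthogonal bases on Looijenga pairs}\label{sec:basis}

In this section we construct the basis $(\theta_p)$, for an arbitrary line bundle.
We first make it orthogonal for monomial valuations (Lemma \ref{lem:monomial}).
Then we show that its leading coefficients are monomials in the parameters (Lemma \ref{lem:edges}), so that no specialization can make them cancel.

\begin{construction}\label{const:family}
Let $\oY$ be a smooth projective toric surface, with coordinates $x_1,x_2$ at a torus fixed point $o$.
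Choose $N$ boundary components, with repetitions allowed, and a monomial coordinate $\xi_i$ on the $i$-th one.
For $a\in T=\Gm^N$, blow up successively the points $\xi_i=-a_i$ on the strict transforms of these components.
We obtain a smooth family $\cY\to T$ of Looijenga pairs $(Y_a,D)$.

Let $\nu$ range over the valuations of the boundary components of $\cY$ and the valuations $\nu_1,\dots,\nu_N$ of the exceptional divisors.
Any class in $\Pic Y_a$ is represented by a divisor $L$ with coefficients $d_\nu$ along these divisors, where $d_\nu=0$ for the two components through $o$.
For a field $\Bbbk$ put
\[R_m(\Bbbk)=\big\{f\in\Bbbk[a^{\pm1},x^{\pm1}]\ \big|\ \nu(f)\ge-md_\nu\text{ for all }\nu\big\}.\]
Then $R_m=R_m(\bbC)$ equals $H^0(\cY,mL)$.
\end{construction}

\begin{theorem}\label{thm:basis}
Each $R_m$ has a $\bbC[T]$-basis $(\theta_p)_{p\in B_m}$ such that for every valued field $(K,\mu)$ over $\bbC$, every $a\in T(K)$ and every $y\in\bbR^2$, the $\theta_p(a)$ are orthogonal for $v_{\mu,y}$ over $K$, and
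\[v_{\mu,y}(\theta_p(a))=\theta_p^\trop(\mu(a),y).\]
\end{theorem}

Let $\eta_i$ be a monomial in $x$ vanishing to order one along the $i$-th chosen component.
Write $f=\sum_jf_j(a,\xi_i)\eta_i^j$.
Then
\begin{equation}\label{eq:nu}
\nu_i(f)\ge c\iff(\xi_i+a_i)^{c-j}\text{ divides }f_j\text{ for all }j<c.
\end{equation}
So $R_m(\Bbbk)$ is the kernel of a matrix defined over $\bbZ[a^{\pm1}]$, acting on the free module spanned by finitely many $x^e$.

Over $\bbF_\ell$, let $\psi$ be the standard Frobenius splitting of a Laurent polynomial ring (see \cite{BK}).
It sends a monomial to its $\ell$-th root if that exists, and to $0$ otherwise.
We have $\psi(g^\ell f)=g\psi(f)$, so \eqref{eq:nu} gives
\begin{equation}\label{eq:psi}
\psi\big(R_{\ell m}(\bbF_\ell)\big)\subset R_m(\bbF_\ell).
\end{equation}

\begin{lemma}\label{lem:monomial}
The module $R_m(\bbQ)$ has a $\bbQ[a^{\pm1}]$-basis $(\theta_p)$ which is orthogonal over $\bbQ(a)$ for every monomial valuation $w\in\bbR^N\times\bbR^2$.
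It gives a basis with the same property over $\bbC$, and over $\bbF_\ell$ for $\ell\gg0$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the wedge product of a maximal linearly independent subset of $R_m(\bbQ)$.
Choose a complete fan in $\bbR^{N+2}$ on whose cones $\Pi^\trop$ is linear, and let $w_1,\dots,w_r$ be integral generators of its rays.
Consider the Rees module
\[\cM_m(\Bbbk)=\bigoplus_{c\in\bbZ^r}\big\{f\in R_m(\Bbbk)\ \big|\ w_i(f)\ge c_i\text{ for all }i\big\}\cdot t^{-c}.\]
It is a $\bbZ^r$-graded module over $\cS=\Bbbk[\hat a^{\pm1}][t_1,\dots,t_r]$, where $\hat a_j=a_jt^{-w(a_j)}$.
It is again the kernel of a matrix defined over $\bbZ$.
So it is finitely generated, and by generic flatness it commutes with reduction modulo $\ell\gg0$, as does its Koszul homology.

We claim that $t_1,\dots,t_r$ is a regular sequence on $\cM_m(\bbF_\ell)$.
Extend $\psi$ to the variables $t$.
Since the $w_i$ take integer values, \eqref{eq:psi} and rounding up give
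\[\psi(t_j^{-1}t_i\cM_{\ell m})\subset t_i\cM_m\qquad\text{for }i\ne j.\]
Suppose $t_jf=\sum_{i<j}t_ig_i$ in $\cM_m$.
Then $f^\ell=\sum_{i<j}t_j^{-1}t_ig_if^{\ell-1}$.
Applying $\psi$ we get $f\in\sum_{i<j}t_i\cM_m$, which proves the claim.

It follows that $\mathrm{Tor}_1^{\cS}(\cM_m(\bbQ),\cS/(t))=0$.
The $w_i$ span $\bbR^{N+2}$ positively.
Hence $\cS$ has degree zero part $\bbQ$, and every nonzero homogeneous element of $\cS/(t)$ is a unit.
By the graded Nakayama lemma, $\cM_m(\bbQ)$ has a homogeneous basis.
Setting $t=1$ gives a basis $(\theta_p)$ of $R_m(\bbQ)$ that is orthogonal for each $w_i$.

Now $\bigwedge\theta_p$ divides $\Pi$, so its tropicalization is linear on each cone.
Thus $(\bigwedge\theta_p)^\trop-\sum\theta_p^\trop$ is convex on each cone.
It is nonnegative by \eqref{eq:hadamard} and vanishes on the rays, so it vanishes everywhere.
This gives orthogonality for all $w$.
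The equality involves only the supports of finitely many polynomials, so it persists over $\bbC$ and modulo $\ell\gg0$.
\end{proof}

The next proposition is where we use that the blown up points are given by units on $T$.

\begin{proposition}\label{prop:mmp}
Let $\theta\in R_m$ and $\lambda\in\bbZ^N$.
Suppose $\init_{(\lambda,y)}\theta=c(a)x^e\neq0$ for all $y$ in a nonempty open set $J\subset\bbR^2$.
Let $H\subset T$ be a prime divisor.
Then there are $y\in J$, $d\ge1$ and $s\in R_{dm}$ such that $\init_{(\lambda,y)}s=u(a)x^{de}$ with $u|_H\ne0$.
\end{proposition}
\begin{proof}
Substitute $a=t^\lambda b$, with $b\in T$.
Choose a smooth toric threefold with coordinates $(t,x)$, projective over $\bbA^1_t$, whose fan has the following properties.
On $0\times\bbR^2$ it refines the fan of $\oY$.
The tropicalizations in $(t,x)$ of $\theta(t^\lambda b,x)$ and of all $\xi_i+t^{\lambda_i}b_i$ are linear on its cones.
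It has a maximal cone $\sigma$ inside the cone over $1\times J$.

Take the product with $T$, and blow up successively the closures of the loci $\xi_i=-t^{\lambda_i}b_i$ in the horizontal boundary divisors.
We obtain $Z\to\bbA^1\times T$.
Let $\Delta$ be the strict transform of the toric boundary.
Then $(Z,\Delta)$ is snc over $T$, we have $K_Z+\Delta\sim0$, and $\Delta$ contains the locus $t=0$.
The minimal strata of $\Delta$ are copies of $T$; let $q$ be the one given by $\sigma$.
We write a subscript $H$ for restriction to $H$.

Let $\Xi$ be the part of the divisor of $\theta$, as a section of $mL$, that lies outside $\Delta$.
It is effective, and by the choice of fan it contains no stratum of $\Delta$.
So $(Z,\Delta+\epsilon\Xi)$ is dlt for small $\epsilon>0$, and its lc centers dominate $T$.
Over the generic point of $T$ it is a threefold, so it has a good minimal model over $\bbA^1$ by \cite{KMM}.
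A dlt pair which has a good minimal model over an open subset of the base meeting the images of all lc centers has one over the whole base, and then the MMP with scaling terminates \cite[Theorem 1.1, Corollary 2.9]{HX}.
So a finite sequence of $\Xi$-negative steps over $\bbA^1\times T$ makes $\Xi$ semiample.

We claim that every step is an isomorphism at the generic point of $q'_H$, for every minimal stratum $q'$.
For this we may shrink $T$ so that $H$ is smooth.
Assume the claim up to some model $(Z',\Delta',\Xi')$.
The pair $(Z',\Delta'+Z'_H)$ is crepant to the snc pair $(Z,\Delta+Z_H)$, all of whose strata contain some $q'_H$.
So it is dlt, and its strata are the birational transforms of those of $(Z,\Delta+Z_H)$.
In particular, for each stratum $W$ of $\Delta'$, the principal divisor $W_H$ is irreducible and normal.
Since $W\not\subset\Xi'$, after subtracting a multiple of $W_H$ we see that $\Xi'|_{W_H}$ is $\bbQ$-linearly equivalent to an effective divisor.

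Suppose the claim fails at the next step.
Then for general $b\in H$, there is a curve $C$ over $(0,b)$ which passes through some $q'_b$ and has $\Xi'\cdot C<0$.
Let $W$ be the smallest stratum of $\Delta'$ containing $C$.
Its fiber $W_b$ has dimension at most two, and $\Xi'|_{W_b}$ is $\bbQ$-effective.
So $W_b\ne C$, and $W_b$ is a normal surface.
By adjunction, its minimal resolution carries an effective anticanonical $\bbQ$-divisor, which near $q'_b$ consists of two reduced curves different from $C$.
So the strict transform of $C$ has anticanonical degree at least $2$.
By the genus formula its self-intersection is nonnegative, so it is nef.
This gives $\Xi'\cdot C\ge0$, a contradiction.

By the claim, for some $d$ there is a function $g\in H^0(Z,d\Xi)$ such that $\Div(g)+d\Xi$ does not contain $q_H$.
Then $g\theta^d$ is a Laurent polynomial satisfying the inequalities that define $R_{dm}$.
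So $g\theta^d=\sum_jt^js_j(a,x)$ with $s_j\in R_{dm}$.
Near the generic point of $q_H$, it is a unit times $t^\gamma x^{de}$ for some $\gamma$.
Hence for $(1,y)$ in the interior of $\sigma$, its initial form is $u(b)t^\gamma x^{de}$ with $u|_H\ne0$.
Returning to the variables $(t,a,x)$, each nonzero $\lambda$-homogeneous part $u'$ of $u$ satisfies $u'(a)x^{de}=\init_{(\lambda,y)}s_j$ for some $j$.
One of these parts is nonzero on $H$.
\end{proof}

\begin{lemma}\label{lem:edges}
Let $(\theta_p)$ be as in Lemma \ref{lem:monomial}.
The exponent of $x$ is nonconstant on every edge of the Newton polytope of $\theta_p$.
\end{lemma}
\begin{proof}
Suppose it is constant on some edge.
The set of weights $w=(\lambda,y)$ that select this edge is open in the $y$-direction.
So we can choose an integral $\lambda$, and an open set $J$ of such $y$, on which $\init_w\theta_q=c_q(a)x^{e_q}$ for every $q\in B_m$.
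Here $c=c_p$ is not a monomial.
By orthogonality the $e_q$ are distinct, and for every $f\in R_m(\bbQ)$ the coefficient of $x^{e_p}$ in $\init_wf$ is divisible by $c$.
The same holds over $\bbF_\ell$ for $\ell\gg0$.

Let $h$ be an irreducible factor of $c$ over $\bbQ$.
Proposition \ref{prop:mmp} gives $w$ and $s\in R_{dm}$ with $\init_ws=ux^{de_p}$ and $h\nmid u$.
Expanding in a $\bbQ$-basis of $\bbC$, we may assume $s\in R_{dm}(\bbQ)$.
Reduce modulo a large prime $\ell=dj+i$, where $0\le i<d$.
For any $\alpha\in\bbZ^N$ we have $\psi(a^\alpha s^j\theta_p^i)\in R_m(\bbF_\ell)$ by \eqref{eq:psi}.
Its initial form is $\psi(a^\alpha u^jc^i)x^{e_p}$, unless this expression is zero.
So $c$ divides $\psi(a^\alpha u^jc^i)$ for all $\alpha$.
From the identity
\[f=\sum_{\alpha\bmod\ell}a^{-\alpha}\psi(a^\alpha f)^\ell\]
we deduce that $c^\ell$ divides $u^jc^i$.
Hence $h$ divides $u^j$ modulo $\ell$.
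But $h$ is a nonunit prime to $u$, and this remains true modulo $\ell\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
Take the basis of Lemma \ref{lem:monomial}, and put $\lambda=\mu(a)$.
For $y$ outside finitely many lines, each $\init_{(\lambda,y)}\theta_p$ involves a single exponent $e_p$ of $x$.
By Lemma \ref{lem:edges} it is a monomial, and by Lemma \ref{lem:monomial} the $e_p$ are distinct.
So in $\theta_p(a)\in K[x^{\pm1}]$, the term with exponent $e_p$ has valuation exactly $\theta_p^\trop(\lambda,y)$, and all other terms have larger valuation.
This proves the theorem for such $y$.
It follows for all $y$ by continuity.
\end{proof}

\section{Weyl group descent}\label{sec:weyl}

The generic fiber in Proposition \ref{prop:fiber} usually has no toric model over $K$, because the Galois group acts on its Picard lattice.
In this section we descend the basis to $T/G$, and show that every such fiber comes from a $K$-point of $T/G$.

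\begin{notation}\label{nota:G}
Call a geometric point $a$ of $T$ \emph{good} if $L$ is nef and big on $Y_a$, $L\cdot D>0$, and $L\cdot C>0$ for every curve $C\not\subset D$.
From now on we assume that a good point exists.

Let $D_1,D_2$ be the components of $D$ through $o$.
A \emph{framing} is a choice of points $p_1\in D_1$ and $p_2\in D_2$ in the smooth locus of $D$.
We frame $Y_a$ by the points with toric coordinate $-1$.
Let $\Lambda\subset\Pic Y_a$ be the orthogonal complement of the other components of $D$.
The \emph{period} of a framed pair is the homomorphism
\[\Lambda\to\Pic^0(D)=\Gm,\qquad\alpha\mapsto\alpha|_D-(\alpha\cdot D_1)p_1-(\alpha\cdot D_2)p_2.\]
The multiplicities at the blown up points give $\Lambda\simeq\bbZ^N$.
By \cite[Lemma 2.8]{GHK}, the period identifies $T$ with $\Hom(\Lambda,\Gm)$ as a group.

Let $C^{++}$ be the part of the positive cone that is nonnegative on all effective classes of square $-1$ and anticanonical degree $1$.
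It is deformation invariant \cite[Lemma 2.13]{GHK}.
Call an isometry \emph{admissible} if it preserves $C^{++}$ and the class of each component of $D$.
Let $G$ be the group of admissible isometries fixing $L$.
It is finite since $L^2>0$, and it acts on $T$ through $\Lambda$.
Let $W_a$ be the group generated by the reflections in the $(-2)$-curves of $Y_a\setminus D$.
Its elements are admissible and fix $a$.
\end{notation}

We use the Torelli theorem of Gross, Hacking and Keel in the following form, see \cite[Theorem 1.8, Remark 1.9, Proposition 2.6]{GHK}.
Isomorphisms are required to preserve each component of $D$.
\begin{enumerate}
\item[(T1)] An automorphism of a framed $Y_a$ acting trivially on $\Pic Y_a$ is the identity.
\item[(T2)] For $g$ admissible, there is $w\in W_a$ such that $gw$ is induced by a framed isomorphism $Y_a\to Y_{ga}$.
\item[(T3)] Some element of $W_aL$ is nef on $Y_a$.
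If $L'$ and $wL'$ are both nef and big, with $w\in W_a$, then $w$ is a product of reflections in $(-2)$-curves of $Y_a\setminus D$ orthogonal to $L'$.
\end{enumerate}
Statement (T3) holds because the nef cone is a fundamental chamber for the reflection group $W_a$.

\begin{lemma}\label{lem:reflection}
The group $G$ is generated by reflections in classes of square $-2$ in $\Lambda$.
\end{lemma}
\begin{proof}
Consider the identity $1\in T$, which is fixed by all admissible isometries.
Choose $w_0\in W_1$ such that $L'=w_0L$ is nef on $Y_1$.
Let $g\in w_0Gw_0^{-1}$.
By (T2), some $gw$ is induced by a framed automorphism $f$ of $Y_1$.
Then $w^{-1}L'$ is nef, so by (T3) $w$ is a product of reflections fixing $L'$.
Hence $f$ fixes $L'$ and acts with finite order on $\Pic Y_1$.
By (T1), $f$ has finite order.
It fixes $D_1\cup D_2$ pointwise, so it acts trivially on the tangent space at $o$.
Thus $f$ is the identity and $g=w^{-1}$.
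\end{proof}

The geometric generic fiber of $\cY\to T$ has no $(-2)$-curves off $D$.
So by (T1) and (T2), the action of $G$ on $\bbC(T)$ lifts uniquely to the generic fiber, preserving the framing.
We lift it to $L$ so that it acts trivially on the generator $1$ of the fiber of $L$ at $o$.
Then $G$ acts on the ring $\bigoplus_mR_m\otimes\bbC(T)$.
It preserves $\dlog x$, as one sees from the residue at $o$.
It multiplies $x_1$ and $x_2$ by units with value $1$ at $o$.

\begin{proposition}\label{prop:invariant}
The basis in Theorem \ref{thm:basis} can be chosen $G$-invariant.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:edges}, the lexicographically least $x$-term of $\theta_p$ has a unit of $\bbC[T]$ as coefficient.
Rescale so that this term is $x^{e_p}$; the $e_p$ are distinct.
For $g\in G$, the least term of $g\theta_p$ is also $x^{e_p}$.
So $g\theta_p=\sum_qc_{pq}\theta_q$, where $(c_{pq})$ is unitriangular over $\bbC(T)$.

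Let $v=v_{\mu,y}$ be a divisorial Gauss valuation of $\bbC(T)(x)$.
By Lemma \ref{lem:gauss}, $G$ permutes such valuations.
So both $(\theta_p)$ and $(g\theta_p)$ are orthogonal for $v$.
They have the same wedge product, hence $\sum v(g\theta_p)=\sum v(\theta_p)$.
Since $c_{pp}=1$ we have $v(g\theta_p)\le v(\theta_p)$, so equality holds for each $p$.
This means
\[\mu(c_{pq})+v(\theta_q)\ge v(\theta_p).\]
Taking $\mu=\ord_H$ for the divisors $H\subset T$, and $y=0$, we get $c_{pq}\in\bbC[T]$.
Taking $\mu$ monomial, we get $c_{pq}^\trop+\theta_q^\trop\ge\theta_p^\trop$.

The averages $\theta'_p=|G|^{-1}\sum_gg\theta_p$ are thus obtained from the $\theta_p$ by a unitriangular matrix over $\bbC[T]$ satisfying the same inequalities.
At any valued point $a$ we then have $v_{\mu,y}(\theta'_p(a))\ge v_{\mu,y}(\theta_p(a))$, and the two bases have the same wedge product.
By \eqref{eq:hadamard}, these are equalities and the $\theta'_p(a)$ are orthogonal.
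\end{proof}

Fix such a basis, and put $B=\coprod_mB_m$.
We have
\begin{equation}\label{eq:product}
\theta_p\theta_q=\sum_rc_{pq}^r\theta_r,\qquad c_{pq}^r\in\bbC[T]^G.
\end{equation}
The first assertion of the next lemma is in \cite{Lo}, and the second is a form of Kottwitz's Newton map \cite{Kot}.
We include the short proof.

\begin{lemma}\label{lem:quotient}
The quotient $T/G$ is an affine toric variety.
For each torus orbit $O$ in it, with cocharacter lattice $N_O$, there is a continuous rational piecewise linear map $\rho\colon N_{O,\bbR}\to\bbR^N$ with the following property.
If a valued point $a$ of $T$ has image $\chi\in O$, then $\mu(a)\in G\cdot\rho(\mu(\chi))$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reflection}, $G$ is the Weyl group of a root system in $\Lambda$.
Let $\alpha_i$ be the simple roots and $\omega_i$ the fundamental weights.
Let $\Lambda_0$ be the projection of $\Lambda$ to $\Lambda_\bbQ^G$.
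Then $\Lambda$ has finite index in $\Lambda'=\Lambda_0\oplus\bigoplus\bbZ\omega_i$.
The ring $\bbC[\Lambda']^G$ is the polynomial ring over $\bbC[\Lambda_0]$ in the orbit sums $\chi_i$ of the $\omega_i$ \cite[VI.3.4]{Bo}.
The $\chi_i$ are homogeneous for the grading by $\Lambda'/\Lambda$.
So the degree zero part $\bbC[\Lambda]^G$ is a normal semigroup algebra.

Lift $a$ to $\Hom(\Lambda',\Gm)$.
The valuations $d_i=\mu(\chi_i(a))\in\bbR\cup\{\infty\}$ and the restriction of $\mu(a)$ to $\Lambda_0$ are determined linearly by $\mu(\chi)$.
Let $\lambda\in G\cdot\mu(a)$ satisfy $\langle\alpha_i,\lambda\rangle\le0$ for all $i$.
Then $\omega_i$ minimizes $\lambda$ on its orbit, and is the only minimizer if $\langle\alpha_i,\lambda\rangle<0$.
So $\langle\omega_i,\lambda\rangle\le d_i$, with equality whenever $\langle\alpha_i,\lambda\rangle<0$.
These conditions say that $\lambda$ is the point of least norm in the polyhedron defined by $\langle\omega_i,\cdot\rangle\le d_i$ and the given values on $\Lambda_0$, for a $G$-invariant Euclidean norm.
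That point is a continuous piecewise linear function of the data.
\end{proof}

\begin{notation}
For $\lambda\in\bbQ^N$, let $\cT(\lambda)$ be the set of functions
\[\tau\colon B\to\bbQ,\qquad\tau(p)=\theta_p^\trop(\lambda,y)+c\deg p,\qquad y\in\bbQ^2,\ c\in\bbQ.\]
The constant $c$ accounts for the choice of a trivialization of $L$.
Since $G$ fixes the $\theta_p$ and permutes the monomial valuations of $\bbC(T)(x)$, we have $\cT(g\lambda)=\cT(\lambda)$.
For $\kappa\in N_{O,\bbQ}$ put $\cT_\kappa=\cT(\rho(\kappa))$.
Thus $\cT(\mu(a))=\cT_{\mu(\chi)}$ whenever $a$ has image $\chi\in O$ and $\mu$ takes rational values.
\end{notation}

\begin{lemma}\label{lem:convexity}
Suppose the character $\beta$ of $O$ occurs in the Laurent polynomial $c_{pq}^r|_O$.
Then for all $\kappa\in N_{O,\bbQ}$ and $\tau\in\cT_\kappa$,
\[\langle\beta,\kappa\rangle+\tau(r)\ge\tau(p)+\tau(q).\]
\end{lemma}
\begin{proof}
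Give $\bbC(O)$ the monomial valuation $\mu$ of weight $\kappa$, and lift the generic point of $O$ to $T$.
Theorem \ref{thm:basis} applied to \eqref{eq:product} gives $\mu(c_{pq}^r)+\tau(r)\ge\tau(p)+\tau(q)$.
Finally $\langle\beta,\kappa\rangle\ge\mu(c_{pq}^r)$.
\end{proof}

For a field $K\supset\bbC$ and $\chi\in(T/G)(K)$, let $A_\chi=\bigoplus_pK\theta_p$ be the graded algebra with structure constants $c_{pq}^r(\chi)$.

\begin{proposition}\label{prop:descent}
The following hold.
\begin{enumerate}
\item Suppose $\chi\in(T/G)(K)$ has a good lift $a\in T(\oK)$.
Then $A_\chi\otimes\oK=\bigoplus_mH^0(Y_a,mL)$, and $\dlog x$ is defined over the function field of $\Proj A_\chi$.
\item Let $(Y,D,L)$ be defined over $K$, with rational nodes and geometrically irreducible boundary components, and geometrically isomorphic to a good fiber.
Then $\bigoplus_mH^0(Y,mL)=A_\chi$ for some $\chi$ and $a$ as in (1), compatibly with an isomorphism $Y_{\oK}\simeq Y_a$.
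\item A generization of a good point is good.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that a framed isomorphism $\phi\colon Y_a\to Y_{ga}$ inducing $g\in G$ pulls $\theta_p(ga)$ back to $\theta_p(a)$.
Contractions of $(-1)$-curves deform, and toric pairs are rigid.
So the toric model $Y_a\to Y_{ga}\to\oY$ extends over the completion of $T$ at $a$.
There it identifies $\cY$, as a framed family, with its pullback under a map to $T$.
Comparing periods, this map is $g$.
By (T1), the identification is generically the action of $g$, so it fixes $\theta_p$.
Now specialize to $a$.

(1) We have $H^1(Y_a,mL)=0$ for $m\ge1$, by Kawamata-Viehweg vanishing for $mL-D$ and because $H^1(D,mL)=0$.
So the $\theta_p(a)$ form a basis of the section ring.
For $\sigma\in\mathrm{Gal}(\oK/K)$, the point $\sigma a$ is good and equals $ga$ for some $g\in G$.
By (T2) and (T3), $g$ is induced by a framed isomorphism $\phi\colon Y_a\to Y_{\sigma a}$.
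By the first paragraph, the Galois action on $\oK(x)$ that fixes $A_\chi$ is $\phi^*\circ\sigma$.
It preserves $\dlog x$.

(2) Choose a framing of $Y$ and a generator of $L$ at $o$, both over $K$.
After a translation in $x$, we have an isomorphism $Y_{\oK}\simeq Y_a$ respecting them, with $a$ good.
Its conjugate by $\sigma$ gives a framed isomorphism $Y_a\to Y_{\sigma a}$ inducing an element $g\in G$, so $\sigma a=ga$.
Hence the image $\chi$ of $a$ is $K$-rational.
By the first paragraph, the sections $\theta_p(a)$ are Galois invariant.

(3) Nefness and intersection numbers are preserved by generization.
Suppose $C\not\subset D$ is a curve with $L\cdot C=0$ on the more general fiber.
Its specialization is supported on $D$, so $C^2\ge0$.
This contradicts the Hodge index theorem.
\end{proof}

\section{Deformations of the coordinate ring}\label{sec:ring}

In this section we prove Theorem \ref{thm:intro_ring}.
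Fix a triple $(X,E,\Theta)$ in $Q$, and put $L=\cO(\Theta)$.
Choose units $z=(z_1,\dots,z_{n-2})$ as in Proposition \ref{prop:fiber}, with generic fiber $(Y,D)$ over $K=\bbC(z)$.
After blowing up nodes, $Y_{\oK}$ has a toric model \cite[Lemma 1.3]{GHK}.
The map $Y\to X_K$ is an embedding on $Y\setminus D$, and its image meets $E_K$ in a curve.
So the pullback of $L$ makes $Y_{\oK}$ a good fiber of a family as in Construction \ref{const:family}.

Let $\chi$ and $a$ be given by Proposition \ref{prop:descent}(2), and let $O$ be the orbit with $\chi\in O(K)$.
The $\theta_p$ become rational sections of powers of $L$ on $X$.
The volume form of $U$ is a constant multiple of
\[\Omega=\dlog x\wedge\dlog z.\]
Indeed the ratio lies in $K$, and it is constant by taking residues along the stratum given by the node $o$.

Call a prime divisor $\Gamma\subset X$ \emph{vertical} if $\mu_\Gamma=\ord_\Gamma|_K$ is nontrivial.

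\begin{lemma}\label{lem:divisors}
Let $\Gamma\subset X$ be a prime divisor which is vertical or contained in $E$.
\begin{enumerate}
\item If $\Gamma\subset E$, then $\mu_\Gamma$ is a monomial valuation, of some weight $u_\Gamma\in\bbZ^{n-2}$.
Otherwise $\mu_\Gamma=\ord_g$ for an irreducible $g\in\bbC[z^{\pm1}]$.
\item In each degree the $\theta_p$ are orthogonal for $\ord_\Gamma$ over $K$, and the function $\tau_\Gamma(p)=\ord_\Gamma\theta_p$ lies in $\cT_{\mu_\Gamma(\chi)}$.
\item We have $\tau_\Gamma=0$ and $\mu_\Gamma(\chi)=0$ for all but finitely many $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\ord_\Gamma$ to the finite extension $K(a)(x)$ of $\bbC(X)$.
By Lemma \ref{lem:gauss},
\[0\le A_{\dlog z}(\mu_\Gamma)\le A_\Omega(\ord_\Gamma).\]
If $\Gamma\subset E$, the right side is $0$.
Otherwise it is $1$, and $\mu_\Gamma$ is a nontrivial integral valuation centered on $\Gm^{n-2}$, because the $z_i$ are units on $U$.
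Then the middle term is at least $1$, with equality only if $\mu_\Gamma=\ord_g$.
This gives (1).
In both cases the second inequality is an equality, so the extension of $\ord_\Gamma$ is a Gauss valuation.
Now (2) follows from Theorem \ref{thm:basis}.
For (3), note that $a$, $x$ and the chosen trivialization of $L$ have zeros or poles over only finitely many $\Gamma$.
\end{proof}

Choose pairwise coprime irreducible Laurent polynomials $g_j$, finite in number, that account for all the exceptions $\Gamma\not\subset E$ in (3).
For each character $\beta$ of $O$ we can write
\begin{equation}\label{eq:chi}
\chi^\beta=\gamma^\beta z^{\zeta(\beta)}\prod_jg_j^{\langle\beta,\kappa_j\rangle},
\end{equation}
with $\gamma\in O(\bbC)$, $\zeta$ linear, and $\kappa_j\in N_O$.
Let $k_j(p)$ be the maximum of $-\tau_\Gamma(p)$ over the $\Gamma$ with $\mu_\Gamma=\ord_{g_j}$.
Such $\Gamma$ exist, since $z$ extends to a surjective morphism after blowing up strata.
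For $\alpha\in\bbZ^{n-2}$, $p\in B$ and a component $\Gamma$ of $E$, put
\[b_{\alpha,p}=z^\alpha\prod_jg_j^{k_j(p)}\theta_p,\qquad
\delta_\Gamma(\alpha,p)=\langle\alpha,u_\Gamma\rangle+\sum_jk_j(p)g_j^\trop(u_\Gamma)+\tau_\Gamma(p).\]

\begin{proposition}\label{prop:ring}
The $b_{\alpha,p}$ with $\delta_\Gamma(\alpha,p)\ge0$ for all $\Gamma\subset E$ form a basis of $\bigoplus_mH^0(X,mL)$.
Those with $\delta_\Gamma(\alpha,p)>0$ span the ideal of $\Gamma$.
\end{proposition}
\begin{proof}
A section of $mL$ on $X$ is a section $\sum c_p\theta_p$ on $Y$ with nonnegative order along all vertical divisors.
By Lemma \ref{lem:divisors}, the conditions along $\Gamma\not\subset E$ say that $c_p\in\prod_jg_j^{k_j(p)}\cdot\bbC[z^{\pm1}]$.
For $\Gamma\subset E$, the same lemma shows that the $b_{\alpha,p}$ of each degree are orthogonal for $\ord_\Gamma$ over $\bbC$, with orders $\delta_\Gamma(\alpha,p)$.
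\end{proof}

\begin{construction}\label{const:deform}
Let $\overline P$ be the product of $O$, the spaces of Laurent polynomials supported on the Newton polytopes of the $g_j$, and the affine space with one coordinate for each basis element of degree one.
Let $P\subset\overline P$ be the torus where all these coefficients are nonzero, and $F=\bbC(P)$.
Let $\tilde\gamma$ and $\tilde g_j$ be the universal point and polynomials.
Define $\tilde\chi\in O(F(z))$ by \eqref{eq:chi} with $\tilde\gamma,\tilde g_j$ in place of $\gamma,g_j$, and put
\[\tilde b_{\alpha,p}=z^\alpha\prod_j\tilde g_j^{k_j(p)}\theta_p\in A_{\tilde\chi}.\]
Let $\cR$ be the free $\bbC[\overline P]$-module spanned by the $\tilde b_{\alpha,p}$ with all $\delta_\Gamma(\alpha,p)\ge0$.
Let $I_\Gamma\subset\cR$ be spanned by those with $\delta_\Gamma(\alpha,p)>0$, and let $\tilde s\in\cR_1$ be the universal element of degree one.
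The given triple determines a point $p_0\in\overline P$.
\end{construction}

\begin{proposition}\label{prop:flat}
The module $\cR$ is a graded subring of $A_{\tilde\chi}$ with the same fraction field, and each $I_\Gamma$ is an ideal.
Over the local ring of $p_0$, the scheme $\Proj\cR$, with the divisors defined by the $I_\Gamma$ and by $\tilde s$, is a family of triples with special fiber $(X,E,\Theta)$.
\end{proposition}
\begin{proof}
By \eqref{eq:product}, the product $\tilde b_{\alpha,p}\tilde b_{\alpha',q}$ is a $\bbC$-linear combination of terms
\[\tilde\gamma^\beta z^{\alpha+\alpha'+\zeta(\beta)}\prod_j\tilde g_j^{d_j}\cdot\tilde b_{0,r},\qquad
d_j=k_j(p)+k_j(q)+\langle\beta,\kappa_j\rangle-k_j(r),\]
where $\beta$ occurs in $c_{pq}^r|_O$.
Choose $\Gamma$ over $g_j$ with $k_j(r)=-\tau_\Gamma(r)$.
Lemma \ref{lem:convexity} for $\kappa_j$ and $\tau_\Gamma$ gives $d_j\ge0$.
So we may expand $\prod\tilde g_j^{d_j}$ into monomials, and the product becomes a $\bbC[\overline P]$-linear combination of elements $\tilde b_{\alpha'',r}$.

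Now let $\Gamma\subset E$.
Every monomial of $\tilde g_j$ has $u_\Gamma$-weight at least $g_j^\trop(u_\Gamma)$.
So for each $\tilde b_{\alpha'',r}$ that occurs,
\[\delta_\Gamma(\alpha'',r)-\delta_\Gamma(\alpha,p)-\delta_\Gamma(\alpha',q)\ge\langle\beta,\mu_\Gamma(\chi)\rangle+\tau_\Gamma(r)-\tau_\Gamma(p)-\tau_\Gamma(q).\]
The right side is nonnegative by Lemma \ref{lem:convexity}.
Hence $\cR$ is a ring and $I_\Gamma$ is an ideal.
The inequality holds for all indices, whatever the signs of the $\delta_\Gamma$.
So any $\tilde b_{\alpha,p}$ is multiplied into $\cR$ by a power of a nonzero homogeneous element of $\bigcap_\Gamma I_\Gamma$.
This gives the statement on fraction fields.

By Proposition \ref{prop:ring}, the fiber of $\cR$ at $p_0$ is the section ring of $X$.
Each $\cR_m$ is free of finite rank, so $\cR$ is finitely generated over the local ring of $p_0$, by Nakayama's lemma.
There $\cR$, $\cR/I_\Gamma$ and $\cR/\tilde s$ are flat.
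A flat deformation of a triple over a local base is a family of triples; here $K+E$ stays trivial because $H^1(X,\cO_X)=0$.
\end{proof}

We obtain a triple $(X_F,E_F,\Theta_F)$ over $F$, and a rational map $\varphi\colon P\dashrightarrow Q$.
The closure of its image contains $(X,E,\Theta)$.

\begin{proposition}\label{prop:dominant}
If $(X,E,\Theta)$ is very general in $Q$, then $\varphi$ is dominant.
\end{proposition}
\begin{proof}
Deformations of $(X,E)$ are unobstructed \cite[\S 4.3.3]{KKP}, and $H^2(X,\cO_X)=H^1(X,L)=0$.
So the stack of triples is smooth and $Q$ is irreducible.
The number $b_1(U)$ is constant on $Q$, so our construction applies at every point of $Q$.

Fix one basis $(\theta_p)$ for each of the countably many polarized families in Construction \ref{const:family}.
The family over $P$ is then determined by $O$, $\zeta$, the $\kappa_j$, the Newton polytopes of the $g_j$, and finitely many $u_\Gamma$ and $\tau_\Gamma$.
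These range over a countable set.
So $Q$ is covered by the closures of countably many such images.
A very general point lies in none of those that are proper subsets.
\end{proof}

This completes the proof of Theorem \ref{thm:intro_ring}, and shows that $Q$ is unirational.

\begin{remark}\label{rem:hypothesis}
The hypothesis on $b_1(U)$ was used twice.
It makes the fibers surfaces, so that Sections \ref{sec:basis} and \ref{sec:weyl} apply.
It also makes the $z_i$ units, which forces every vertical divisor in Lemma \ref{lem:divisors} to be a Gauss valuation.
For a fibration that is only a rational map on $U$, the second point can fail, and Proposition \ref{prop:ring} with it.
\end{remark}

\section{Stable limits and the toric cover}\label{sec:limits}

In this section we extend $\varphi$ to a toric compactification of an isogenous cover of $P$.
We first identify the volume form of the generic member, and then read off its stable limits from the basis.

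The point $\tilde\chi$ specializes to $\chi$.
By going-down for $T\to T/G$, it has a lift $\tilde a$ specializing to $a$, which is good by Proposition \ref{prop:descent}(3).
By Propositions \ref{prop:descent}(1) and \ref{prop:flat}, the field $F(z)(\tilde a)(x)$ is a finite extension of $F(X_F)$, and $\Omega=\dlog x\wedge\dlog z$ is a rational form on $X_F$.

Let $\nu$ be a trivial or divisorial valuation, with rational values, on a finite extension $F'$ of $F$.
Call a valuation of $F'(X_F)$ \emph{skeletal} over $\nu$ if it is the restriction of some $v_{\mu,y}$, where $\mu$ extends the Gauss valuation $v_{\nu,u}$ of $F'(z)$, and $u\in\bbQ^{n-2}$, $y\in\bbQ^2$.
By Theorem \ref{thm:basis}, the $\tilde b_{\alpha,p}$ of each degree are orthogonal over $F'$ for every skeletal valuation $v$.
Moreover, up to adding a multiple of the degree,
\begin{equation}\label{eq:values}
v(\tilde b_{\alpha,p})=\langle\alpha,u\rangle+\sum_jk_j(p)\mu(\tilde g_j)+\tau(p),
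\end{equation}
where for each $u$ the function $\tau$ ranges over all of $\cT_{\mu(\tilde\chi)}$.

\begin{lemma}\label{lem:form}
The form $\Omega$ generates $K_{X_F}+E_F$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gauss} applied twice, $\Omega$ has at most simple poles, and each pole is a nontrivial skeletal valuation $v$ over the trivial valuation of $F$.
It suffices to show that such a $v$ is centered in $E_F$.

The polynomials $\tilde g_j$ and $g_j$ have the same Newton polytopes.
So the function \eqref{eq:values} also gives the values on the $b_{\alpha,p}$ of a valuation $v_0$ of $\bbC(X)$, obtained in the same way from $u$ and $a$.
This function is not proportional to the degree, since $v$ is nontrivial.
Thus $v_0$ is a nontrivial lc place of $(X,E)$, and is centered in some component $\Gamma$ of $E$.
A valuation is centered in $\Gamma$ exactly when, in large degree, its minimum on the basis is not attained on $I_\Gamma$.
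So $v$ is centered in the corresponding component of $E_F$.
\end{proof}

We recall the structure of stable limits from \cite{KX2}.
For small $\epsilon$, the space $\oQ$ is projective and independent of $\epsilon$.
Given a divisorial valuation of $F$, after a finite extension $(F',\nu)$ the generic triple extends to a stable family $(\cX,\cE+\epsilon\Theta)$ over the valuation ring.
Its central fiber $X_0$ is reduced, and $(\cX,\cE+X_0)$ is lc with $\bbQ$-trivial log canonical class.
The divisor $\Theta$ is $\bbQ$-Cartier and ample, and contains no lc center of $(\cX,\cE+X_0)$.

The central fibers are bounded.
So we can fix one large and divisible $m$ such that in all these families $m\Theta$ is very ample, the sections of its multiples restrict onto those on $X_0$, the fiber $X_0$ is cut out by quadrics, and $\cE$ is cut out by sections of $m\Theta$.
We also take $m$ so large that, for each multiple $m'$ of $m$, the functions $\tilde b/\tilde s^{m'}$ form a basis of $H^0(X_F,m'\Theta_F)$.
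Here $\tilde b$ runs through the basis of $\cR_{m'}$.
Likewise we ask that those with $\tilde b\in\bigcap I_\Gamma$ span the sections vanishing on $E_F$.

Let $N_P$ be the cocharacter lattice of $P$, and let $\trop(\nu)\in N_{P,\bbQ}$ be given by the valuations of the characters.

\begin{proposition}\label{prop:lattice}
For each basis element $\tilde b$ of degree $m'\in\{m,2m\}$ there is a continuous rational piecewise linear function $h_{\tilde b}$ on $N_{P,\bbR}$ such that, for every $\nu$ and $\cX$ as above,
\[H^0(\cX,m'\Theta)=\Big\{\sum c_{\tilde b}\,\tilde b/\tilde s^{m'}\ \Big|\ c_{\tilde b}\in F',\ \nu(c_{\tilde b})\ge h_{\tilde b}(\trop(\nu))\Big\}.\]
\end{proposition}
\begin{proof}
Choose a top form $\eta$ of $F'$ with $A_\eta(\nu)=0$.
By Lemma \ref{lem:form}, the divisor $\Div(\Omega\wedge\eta)+\cE+X_0$ is supported on $X_0$.
It is $\bbQ$-trivial, so it is a multiple of $X_0$.
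Hence on divisorial valuations extending $\nu$, the log discrepancy of $(\cX,\cE+X_0)$ differs from $A_{\Omega\wedge\eta}$ by a constant.
Both have minimum zero, so they agree.
By Lemma \ref{lem:gauss}, the lc places over $\nu$ are exactly the skeletal valuations.

The components of $X_0$ are lc places, and $\Theta$ contains no lc center.
So a section $f$ of $m'\Theta_F$, viewed as a rational function, extends over $\cX$ if and only if $v(f)\ge0$ for all skeletal $v$.
By orthogonality, this means
\[\nu(c_{\tilde b})\ge\sup_v\big(m'v(\tilde s)-v(\tilde b)\big)\qquad\text{for all }\tilde b.\]

The coefficients of $\tilde\gamma$, $\tilde g_j$ and $\tilde s$ are characters of $P$.
So $\mu(\tilde g_j)$ and $\mu(\tilde\chi)$ are fixed piecewise linear functions of $(\trop(\nu),u)$.
We may parametrize $\tau$ in \eqref{eq:values} by $y$, as $\tau(p)=\theta_p^\trop(\rho(\mu(\tilde\chi)),y)$.
Using orthogonality in degree one for $v(\tilde s)$, the expression under the supremum becomes a fixed continuous rational piecewise linear function of $(\trop(\nu),u,y)$.
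Let $h_{\tilde b}$ be its supremum over $(u,y)$.
This is finite at $\trop(\nu)$, because some nonzero multiple of $\tilde b/\tilde s^{m'}$ extends over $\cX$.
It is a supremum of uniformly Lipschitz functions, so it is finite and continuous everywhere.
Its graph is semilinear over $\bbQ$, so it is rational piecewise linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose the triple very general, so that $\varphi\colon P\dashrightarrow\oQ$ is dominant by Proposition \ref{prop:dominant}.
Choose a complete fan on whose cones the finitely many $h_{\tilde b}$ are linear.
Replace $P$ by an isogenous torus, so that they are integral.
Let $V$ be the associated complete toric variety.

Fix a maximal cone $\sigma$, with affine chart $V_\sigma$.
On $\sigma$, each $h_{\tilde b}$ is given by a character of $P$; let $b'$ be $\tilde b$ multiplied by this character.
By Proposition \ref{prop:lattice}, whenever $\trop(\nu)\in\sigma$, the $b'/\tilde s^{m'}$ form a basis of $H^0(\cX,m'\Theta)$ over the valuation ring.

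Consider the structure constants of the multiplication $\cR_m\times\cR_m\to\cR_{2m}$, and the coefficients of $\tilde s^m$, in the basis $(b')$.
They are Laurent polynomials on $P$.
By the previous paragraph they have nonnegative value under every monomial valuation in $\sigma$.
So they are regular on $V_\sigma$.

Let $t\in V_\sigma$ be a closed point, and $\nu$ any divisorial valuation centered at $t$.
Then $\trop(\nu)\in\sigma$, so the $b'$ of degree $m$ embed the central fiber $X_0$ in projective space.
The quadrics defining $X_0$ are determined by the values at $t$ of the structure constants.
The divisor $m\Theta|_{X_0}$ is determined by the values at $t$ of the coefficients of $\tilde s^m$.
The boundary is the zero locus of the $b'$ with $\tilde b\in\bigcap I_\Gamma$.
Hence the stable limit along $\nu$ depends only on $t$.

Every closed point over $t$ in the closure of the graph of $\varphi$ is the center of such a valuation.
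So this closure is finite and birational over $V$.
Since $V$ is normal, $\varphi$ extends to a morphism $V\to\oQ$, which is surjective.
Let $V\to V'\to\oQ$ be its Stein factorization.
The torus action descends to the normal variety $V'$ and has a dense orbit there.
So $V'$ is a complete toric variety, and $V'\to\oQ$ is finite and surjective.
\end{proof}

\begin{thebibliography}{CMMM}
\bibitem[Al]{Al} V. Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).
\bibitem[AAB]{AAB} V. Alexeev, H. Arg\"uz and P. Bousseau, \emph{The KSBA moduli space of stable log Calabi-Yau surfaces}, arXiv:2402.15117.
\bibitem[BL]{BL} H. Blum and Y. Liu, \emph{Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.
\bibitem[Bo]{Bo} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.
\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
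\bibitem[CMMM]{CMMM} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.
\bibitem[CG]{CG} C. H. Clemens and P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).
\bibitem[FMW]{FMW} R. Friedman, J. Morgan and E. Witten, \emph{Vector bundles and F theory}, Comm. Math. Phys. 187 (1997).
\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).
\bibitem[HKY]{HKY} P. Hacking, S. Keel and T. Y. Yu, \emph{Secondary fan, theta functions and moduli of Calabi-Yau pairs}, arXiv:2008.02299.
\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich and T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
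\bibitem[KMM]{KMM} S. Keel, K. Matsuki and J. McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994); corrections, 122 (2004).
\bibitem[KWY]{KWY} S. Keel, L. White and T. Y. Yu, \emph{Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.
\bibitem[KY]{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. 198 (2023).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KX1]{KX1} J. Koll\'ar and C. Xu, \emph{The dual complex of Calabi-Yau pairs}, Invent. Math. 205 (2016).
\bibitem[KX2]{KX2} J. Koll\'ar and C. Xu, \emph{Moduli of polarized Calabi-Yau pairs}, Acta Math. Sin. (Engl. Ser.) 36 (2020).
\bibitem[Kot]{Kot} R. Kottwitz, \emph{Dimensions of Newton strata in the adjoint quotient of reductive groups}, arXiv:math/0601196.
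\bibitem[Lo]{Lo} M. Lorenz, \emph{Multiplicative invariants and semigroup algebras}, arXiv:math/9901119.
\bibitem[Ma]{Ma} T. Mandel, \emph{Tropical theta functions and log Calabi-Yau surfaces}, Selecta Math. 22 (2016).
\bibitem[MY]{MY} J. Moraga and J. I. Y\'a\~nez, \emph{Calabi-Yau pairs of complexity two}, arXiv:2412.18830.
\end{thebibliography}

\end{document}
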